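\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\title{Non-constant blow-up limits at singularities of the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

We study singularities of the system
\begin{equation}\label{NS}
\partial_tv+\dv(v\otimes v)-\Delta v+\nabla q=f,\qquad \dv v=0,\qquad v|_{\partial\Omega}=0 .
\end{equation}
The model case is the initial boundary value problem in $\Omega=\R^3_+=\{x_3>0\}$ with $f=0$. Our aim is to show that zooming in on a singularity can always be arranged so that the limit has non-zero vorticity.

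Let $G$ be $\R^3$ or $\R^3_+$. A \emph{mild bounded ancient solution} in $G$ is a bounded divergence free field $u$ such that, for all $t_0<t<0$,
\begin{equation}\label{mild}
u(x,t)=\int_G\mathcal G(x,y,t-t_0)u(y,t_0)\,dy+\int_{t_0}^t\!\int_G\mathcal K(x,y,t-s)(u\otimes u)(y,s)\,dy\,ds .
\end{equation}
Here $\mathcal G$ and $\mathcal K$ are the kernels of the Stokes system, see \cite{KNSS,Sol}. By \cite{BS}, this agrees with the definition through the pressure used in \cite{SS}. Koch, Nadirashvili, Seregin and \v Sver\'ak \cite{KNSS} showed that a blow-up in the whole space generates a non-zero solution of this kind. Seregin and \v Sver\'ak \cite{SS} proved that a blow-up in the half space generates one in $\R^3$ or in $\R^3_+$. Albritton and Barker \cite{AB2} localised that theorem and extended it to $C^3$ boundaries, which they expected could be weakened to $C^2$.

In all these results the limit may be a constant vector, as is already pointed out in \cite{KNSS}. Constants can be excluded under a Type I assumption, that is, when a scale-invariant quantity is bounded; see \cite{AB1,BP,S1}. For Type II singularities, non-trivial solutions of the Euler equations have been obtained as limits under hypotheses on the growth of the solution, by Seregin \cite{S2,S3} and, for axisymmetric flows, by Constantin, Ignatova and Vicol \cite{CIV}. Lists of alternatives that contain an Euler limit, but also possible losses of compactness, are proposed in \cite{Sh}. We make no assumption on the rate or the shape of the blow-up.

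Our setting is local. Either $\Omega=\R^3$, or $\Omega=\{x_3>\varphi(x')\}$ with $\varphi\in C^1$, $\varphi(0)=0$ and $\nabla\varphi(0)=0$. We assume the following.
\begin{itemize}
\item[(H1)] $v\in L_3$, $q\in L_{3/2}$ and $f\in L_\infty$ satisfy the differential equations in (\ref{NS}) in $(\Omega\cap B(1))\times]0,T[$ in the sense of distributions.
\item[(H2)] There is $\alpha>0$ such that, for each $T'<T$, the extension of $v$ by zero is bounded and continuous in $B(1)\times[0,T']$, and $\alpha$-H\"older in $x$ uniformly in $t\le T'$. We may and do take $\alpha\le1/6$.
\item[(H3)] $v$ is unbounded in $B(\delta)\times]0,T[$ for every $\delta>0$.
\end{itemize}
After a translation and a dilation, these conditions hold for a strong solution in $\R^3_+$ that blows up at time $T$; see \cite[Section 3]{SS} for the existence of a singular point and \cite{GS} for the pressure. The suitable weak solutions of \cite{AB2} are reduced to this setting by partial regularity, as in that paper.

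Given a time $t_0$, a $C^1$ curve $X$ and numbers $A,L,\tau>0$, we consider the rescaling
\begin{equation}\label{resc}
u(y,s)=\frac{v(X(t)+Ly,t)-X'(t)}{A},\qquad t=t_0+\tau s .
\end{equation}
Tested with divergence free fields, it satisfies
\begin{equation}\label{gen}
\partial_su+\lambda\dv(u\otimes u)-\nu\Delta u+\nabla p=\frac\tau Af,\qquad \lambda=\frac{A\tau}L,\quad\nu=\frac\tau{L^2}.
\end{equation}
Unless stated otherwise $\tau=L/A$, so that $\lambda=1$ and $\nu=1/(AL)$. An \emph{ancient solution} in $G$ solves (\ref{gen}) with $f=0$ in $G\times]-\infty,0[$, and its extension by zero is locally integrable and divergence free in $\R^3$. For $G=\R^3_+$ the last requirement means that $u_3=0$ on the wall.

\begin{definition}
An ancient solution $u$ in $G$ is a blow-up limit of $v$ if it is the limit in $L_{2,\rm loc}(G\times]-\infty,0])$ of rescalings (\ref{resc}) with base times $t_k\to T-0$, $X_k(t_k)\to0$, $L_k\to0$ and $1/(A_kL_k)\to\nu\in\{0,1\}$. If $G=\R^3_+$, each $X_k$ must be a fixed point of $\partial\Omega$.
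\end{definition}

Put $Q(z_0,r)=B(x_0,r)\times]t_0-r^2,t_0[$ for $z_0=(x_0,t_0)$. The main result is as follows.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)} and let $0<\sigma<1$. Then $v$ has a blow-up limit $u$ with $\curl u\not\equiv0$ that is of one of the following types:
\begin{itemize}
\item[\rm(A)] a mild bounded ancient solution in $\R^3_+$ with $|u(x,t)|\le Cx_3^{-\sigma}$;
\item[\rm(B)] a mild bounded ancient solution in $\R^3$ with the Type I bound
\begin{equation}\label{typeI}
\sup_{z_0,\,r}\ \frac1{r^2}\int_{Q(z_0,r)}|u|^3\,dz<\infty ;
\end{equation}
\item[\rm(C)] an ancient solution of the Euler equations in $\R^3_+$, continuous for $x_3>0$, with $|u(x,t)|\le Cx_3^{-\sigma}$;
\item[\rm(D)] an ancient solution of the Euler equations in $\R^3$ with
\begin{equation}\label{sub}
\int_{-R}^0\int_{B(r)}|u|^2\,dx\,dt\le C(R)\,r^4\qquad\text{for all } r,R\ge1 .
\end{equation}
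\end{itemize}
In cases {\rm(A)--(C)} the convergence is locally uniform.
\end{theorem}

Thus the limit is neither a constant nor a potential flow, and by (\ref{sub}) it is not a linear flow either. The viscous limits are still bounded, and in addition they decay at the critical rate in $\R^3$ and at an almost critical rate in $\R^3_+$. Consequently, if the Liouville conjectures of \cite{KNSS,SS} hold merely in the classes (A) and (B), then every singularity has a non-trivial inviscid limit. In the other direction, if $r^{-1}\int_{B(x,r)}|v(\cdot,t)|^2$ is bounded near the origin uniformly in $x,r,t$, then scaling shows that all limits with $\nu=0$ are constant in space. So (C) and (D) occur only at Type II singularities.

Along the way we extend the theorem of \cite{SS,AB2}, in its original form, to $C^1$ boundaries.

\begin{theorem}\label{bounded}
Assume {\rm(H1)--(H3)}. Then $v$ has a blow-up limit which is a mild bounded ancient solution in $\R^3$ or $\R^3_+$ with $\max|u|=1$.
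\end{theorem}

We do not reach $\sigma=1$ in (A), and we do not show that an inviscid limit is unsteady or satisfies an energy inequality. Nor do we remove the inviscid alternatives, and we do not expect this to be possible under (H1)--(H3). Indeed, the blow-up with a smooth force found by OpenAI, see \cite{LR}, has a core whose Reynolds number tends to infinity; we have not computed its limits. The paper \cite{LR} also reports an announcement of unforced Type I blow-up by Alp\"oge and Buckmaster. Neither result is used here.

The proof rescales at the maximum of a weighted H\"older quotient rather than of $|v|$. If this gives a viscous limit in $\R^3$ that is not of Type I, we zoom out on it. When compactness is then lost, we find a smaller scale and a trajectory along which it is restored while the Reynolds number stays large. Several tools are borrowed. Proving estimates by blow-up follows Simon \cite{Si} and, for the Stokes system, Abe and Giga \cite{AG}. Frames that follow a mollified velocity, and maximal functions along them, come from Vasseur \cite{V} and Yang \cite{Y}. The choices of scale are variants of P\'olya peaks. Passing to the limit without the pressure is also used in \cite{CIV}.

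\section{Preliminaries}

Fix a radial mollifier $\chi\ge0$ supported in $B(1)$, and put $\chi_r=r^{-3}\chi(\cdot/r)$ and $S_rw=\chi_r*w$. Let $[w]_{x,r}$ be the supremum of $|\int w\cdot\psi|$ over $\psi\in C_0^\infty(B(x,r))$ with $|\nabla^j\psi|\le r^{-3-j}$ for $j\le3$. Let $[w]^0_{x,r}$ be the same supremum over divergence free $\psi$, with the bounds required only for $j\le2$.

Let $\Gamma=-1/(4\pi|x|)$. By Newton's theorem, $\Gamma_r=\Gamma-S_r\Gamma$ vanishes outside $B(r)$. Since $\Delta=\nabla\dv-\curl\curl$, a divergence free $w$ satisfies
\begin{equation}\label{newton}
\int w\cdot(\psi-S_r\psi)=-\int w\cdot\curl\curl(\Gamma_r*\psi).
\end{equation}
In the same way, for $r<R$ each component of $S_rw(x)-S_Rw(x)$ is the integral of $w$ against a smooth divergence free field supported in $B(x,R)$, and
\begin{equation}\label{tele}
|S_rw(x)-S_Rw(x)|\le C[w]^0_{x,R}\qquad(r\le R\le2r).
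\end{equation}
A solution of (\ref{gen}) with right-hand side $g$ obeys
\begin{equation}\label{eq0}
[u(s)-u(s')]^0_{x,r}\le C\int_{s'}^s\Big(\frac\lambda r\sup|u|\,\osc u+\frac\nu{r^2}\osc u+\sup|g|\Big)ds'',
\end{equation}
where $\sup$ and $\osc$ are taken over $B(x,r)$.

\begin{lemma}\label{pot}
Let $U\in L_{1,\rm loc}(\R^3)$ be divergence free, vanish outside $G$, and be curl free in $G$. If the mean of $|U|$ over $B(R)$ is $o(R)$ as $R\to\infty$, then $U$ is constant in $G$.
\end{lemma}

\noindent\textsc{Proof.} We have $U=\nabla H$ in $G$. If $G=\R^3_+$, extend $H$ evenly. The gradient of the extension is the sum of $U$ and its mirror image, so it is divergence free. In both cases $\nabla H$ is an entire harmonic field of sublinear growth. $\Box$

\medskip
We shall often use the bound
\begin{equation}\label{hol}
|u(x,s)-u(y,s)|\le K|x-y|^\alpha .
\end{equation}

\begin{lemma}\label{comp}
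Let $u_k$ be continuous rescalings with $\lambda_k\to\lambda$, $\nu_k\to\nu$ and right-hand sides tending to zero uniformly, in regions that exhaust $G\times]-\infty,0]$. Suppose that one of the following holds on every bounded set for large $k$, with $K$ independent of the set:
\begin{itemize}
\item[\rm(a)] $G=\R^3$, (\ref{hol}) holds, and $u_k(0,s)=0$;
\item[\rm(b)] $G=\R^3$, (\ref{hol}) holds, $|u_k|\le K$, and $|S_ru_k(0,s)-S_ru_k(0,s')|\le Kr^{-1/6}$ for $r\ge1$, $|s-s'|\le1$;
\item[\rm(c)] $G=\R^3_+$, and (\ref{hol}) holds for the extensions by zero;
\item[\rm(d)] $G=\R^3_+$, $|u_k|\le K\rho_k^{-\sigma}$, where $\rho_k$ is the distance to the rescaled boundary, and the $u_k$ are equicontinuous in $y$ on compact subsets of $G\times]-\infty,0]$.
\end{itemize}
Then a subsequence converges to an ancient solution locally uniformly in $G\times]-\infty,0]$, and up to the wall in case {\rm(c)}.
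\end{lemma}

\noindent\textsc{Proof.} It suffices to prove equicontinuity in time. Let $s_k,s_k'\to s$. Along a subsequence, $u_k(\cdot,s_k)\to U$ and $u_k(\cdot,s_k')\to U'$ locally uniformly in $G$ and in $L_{1,\rm loc}(\R^3)$. In case (d) this uses $\sigma<1$. Both limits are divergence free in $\R^3$, and $\curl(U-U')=0$ in $G$ by (\ref{eq0}). By Lemma \ref{pot}, $U-U'$ is constant in $G$. The constant is zero: use the value at the origin in (a), the means as $r\to\infty$ in (b), the value on the wall in (c), and the decay in (d). $\Box$

\medskip
The next lemma replaces pressure estimates near the wall. It is proved in Appendix I.

\begin{lemma}\label{divcurl}
There are $\varepsilon_0,C>0$ with the following property. Let $B$ be a ball of radius $R$, and let $\mathcal O$ be $B$ or the part of $B$ above a graph with Lipschitz constant at most $\varepsilon_0$. Put $d=\dist(x,\partial B)$ and $h=\dist(x,\partial\mathcal O)$. Let $w\in L_\infty(B)$ be divergence free and vanish outside $\mathcal O$. If
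$$[w]^0_{x,h/2}\le a\,h^{-1/6},\qquad [w]_{x,h/4}\le a\,R^{-1/6}(R/h)^3\qquad\text{for all }x\in\mathcal O,$$
then $[w]_{x,h/4}\le Ca\,h^{-1/6}(R/d)^3$ for all $x\in\mathcal O$.
\end{lemma}

Put $c_R=0$ if $G=\R^3$ and $c_R=5Re_3$ if $G=\R^3_+$. Solutions driven by a pressure gradient at infinity are excluded by the condition
\begin{equation}\label{M}
S_Ru(c_R,s)-S_Ru(c_R,s')\to0\quad\text{as }R\to\infty,\text{ locally uniformly in }s,s' .
\end{equation}
The following lemma is proved in Appendix II.

\begin{lemma}\label{liou}
Let $u$ be an ancient solution with $\nu=1$ whose extension by zero is continuous.

{\rm(a)} Let $\lambda=0$, and let the extension satisfy (\ref{hol}). If $G=\R^3$, then $u$ does not depend on $x$. If $G=\R^3_+$ and (\ref{M}) holds, then $u=0$.

{\rm(b)} If $\lambda=1$, $u$ is bounded and (\ref{M}) holds, then $u$ is a mild bounded ancient solution.
\end{lemma}

\section{Scaling}

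From now on $v$ is extended by zero. By (H2) the extension is divergence free. Let $\rho(x)=\dist(x,\partial\Omega)$, with $\rho=\infty$ if $\Omega=\R^3$. Constants may depend on the solution, but not on the sequences chosen below. We pass to subsequences freely and often drop the index $k$.

Test (\ref{NS}) with a field supported in $B(x,r)\subset\Omega\cap B(1)$ and use (H1) and H\"older's inequality. This gives
\begin{equation}\label{press}
[v(t)-v(t')]_{x,r}\le Cr^{-3}|t-t'|^{1/3},\qquad [v(t)]_{x,r}\le Cr^{-3}.
\end{equation}
We shall not use $q$ again. Fix $\delta_0<1$ such that $|\nabla\varphi|\le\varepsilon_0$ for $|x'|\le\delta_0$.

\begin{lemma}\label{incr}
Let $B=B(x_0,D)\subset B(\delta_0)$, $0<L\le D$ and $A\ge L^\alpha D^{-4}$. Suppose that in $B\times[0,t_0]$
$$|v|\le K/L,\qquad|v(x,t)-v(y,t)|\le KA(|x-y|/L)^\alpha .$$
Let $x\in\Omega\cap B(x_0,D/2)$, $h=\dist(x,\partial(\Omega\cap B))$ and $L\le r\le h/4$. Then
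$$|S_rv(x,t)-S_rv(x,t')|\le C(K)A(L/r)^{1/6}\qquad(t,t'\le t_0,\ |t-t'|\le L^2).$$
\end{lemma}

\noindent\textsc{Proof.} Let $w=v(t)-v(t')$ and $B(y,r)\subset\Omega\cap B$. Divergence free test fields have mean zero, so $[w]^0_{y,r}\le CA$ for $r\le L$. For $r\ge L$, (\ref{eq0}) gives $[w]^0_{y,r}\le CA(L/r)^{1-\alpha}+CL^2$. In both cases
$$[w]^0_{y,r}\le CA(L/r)^{1/6}.$$
By (\ref{press}), $[w]_{y,r}\le Cr^{-3}L^{2/3}\le Cr^{-3}AL^{1/6}D^4$. Lemma \ref{divcurl} applies with $a=CAL^{1/6}$ and gives the claim for $r=h/4$. For smaller $r$, sum (\ref{tele}) over dyadic radii. $\Box$

\begin{pro}\label{holder}
After decreasing $\delta_0$, the following holds. If $B(x_0,D)\subset B(\delta_0)$, $t_0<T$, $M\ge D^{-4}$ and $|v|\le M$ in $B(x_0,D)\times[0,t_0]$, then
$$|v(x,t)-v(y,t)|\le CM^{1+\alpha}|x-y|^\alpha\qquad\text{for }x,y\in B(x_0,D/2),\ t\le t_0 .$$
\end{pro}

\noindent\textsc{Proof.} Pairs with $|x-y|\ge D/4$ are harmless because $MD\ge1$. With $d(x)=\dist(x,\partial B(x_0,D))$, put
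$$H=\sup\Big\{\Big(\frac{d(x)}D\Big)^4\frac{|v(x,t)-v(y,t)|}{|x-y|^\alpha}:\ x\in B(x_0,D),\ |x-y|\le\frac{d(x)}2,\ t\le t_0\Big\}.$$
If the claim fails, then $H/M^{1+\alpha}\to\infty$ along a sequence of balls contained in $B(1/k)$. Choose $(x_k,y_k,t_k)$ realising at least $H/2$, and put
$$L=|x_k-y_k|,\qquad A=|v(x_k,t_k)-v(y_k,t_k)|,\qquad D'=d(x_k)/5 .$$
Then $|v(x,t)-v(y,t)|\le5A(|x-y|/L)^\alpha$ in $B(x_k,D')\times[0,t_k]$. Since $A\le2M$, we have $(ML)^\alpha=o((D'/D)^4)$. Hence $ML\to0$ and $L/D'\to0$. Moreover $D'^4A/L^\alpha\ge cD^4H\to\infty$, and (H2) shows that $t_k\to T$.

Rescale with base time $t_k$ and $\tau=L^2$. Then $\nu=1$, $\lambda=AL\to0$, and the force is $O(L^{2-\alpha})$.

Suppose that $\dist(x_k,\R^3\setminus\Omega)/L\to\infty$. Let $X$ be a solution of $X'=v(X,t)$, $X(t_k)=x_k$, which exists by Peano's theorem. On bounded intervals of $s$ it moves by $O(ML^2)=o(L)$. Lemma \ref{comp}(a) gives a Stokes solution that satisfies (\ref{hol}) and is not constant in space at $s=0$. This contradicts Lemma \ref{liou}(a).

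Otherwise let $X$ be a boundary point nearest to $x_k$. Since $\varphi\in C^1$ and $X\to0$, the rescaled domains converge to $\R^3_+$. Lemma \ref{comp}(c) gives a non-zero Stokes solution, which satisfies (\ref{M}) by Lemma \ref{incr}. This again contradicts Lemma \ref{liou}(a). $\Box$

\begin{pro}\label{blim}
Let $x_k\to0$, $x_k\in\Omega$, $D_k\to0$, $t_k\to T-0$ and $M_kD_k^4\to\infty$. Suppose that $|v|\le KM_k$ in $B(x_k,D_k)\times[0,t_k]$. Let $X_k=x_k$ if $\rho(x_k)M_k\to\infty$, and let $X_k$ be a nearest boundary point if $\rho(x_k)M_k$ is bounded. Then a subsequence of the rescalings with $A_k=1/L_k=M_k$ converges locally uniformly to a mild bounded ancient solution, in $\R^3$ or in $\R^3_+$ respectively.
\end{pro}

\noindent\textsc{Proof.} Proposition \ref{holder} gives (\ref{hol}), so Lemma \ref{incr} applies in $B(x_k,D_k/2)$. Hence we can use Lemma \ref{comp}(b) or (c), and the limit satisfies (\ref{M}). We conclude by Lemma \ref{liou}(b). $\Box$

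\medskip\noindent\textsc{Proof of Theorem \ref{bounded}.} Let $d(x)=\dist(x,\partial B(1/k))$. By (H3) there is $t_0<T$ such that the maximum of $d^4|v|$ over $B(1/k)\times[0,t_0]$ exceeds $k$. Let it be attained at $(x_k,t_k)$. Apply Proposition \ref{blim} with $M_k=|v(x_k,t_k)|$, $D_k=d(x_k)/2$ and $K=16$. On bounded rescaled sets $d/d(x_k)\to1$, so $\max|u|=1$. $\Box$

\begin{lemma}\label{sup}
Let $B(x_0,D)\subset B(\delta_0)$, $t_0<T$ and $0<\eta\le D^4$. If $|v|\le\eta^{\sigma-1}\rho^{-\sigma}$ in $B(x_0,D)\times[0,t_0]$, then $|v|\le C/\eta$ in $B(x_0,D/2)\times[0,t_0]$.
\end{lemma}

\noindent\textsc{Proof.} Let $(x,t)$ maximise $d^4|v|$, where $d$ is the distance to $\partial B(x_0,D)$, and put $M=|v(x,t)|$. If $Md(x)^4\le16$, we are done. Otherwise Proposition \ref{holder} applies in $B(x,d(x)/2)$ with the bound $16M$. Either $\rho(x)\ge d(x)/4$, or comparison with a boundary point gives $M\le CM^{1+\alpha}\rho(x)^\alpha$. In both cases $M\rho(x)\ge c$. Therefore $M\le C\eta^{\sigma-1}M^\sigma$, that is, $M\le C/\eta$. Finally, $|v|\le16M$ in the smaller ball. $\Box$

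\medskip
We now choose the points used for Theorem \ref{main}. For large $k$ put $d(x)=\dist(x,\partial B(1/k))$ and $h=\min(\rho,d)$. For $x\in\Omega\cap B(1/k)$ and $0<|x-y|\le h(x)/2$, define
$$\Theta(x,y,t)=|v(x,t)|+\Big(\frac{h(x)}{|x-y|}\Big)^\alpha|v(x,t)-v(y,t)| .$$
The supremum of $d(x)^4h(x)^\sigma\Theta$ over $t\le t_0$ is finite for $t_0<T$. It tends to infinity as $t_0\to T$, since otherwise $v$ would be bounded near the origin (by Lemma \ref{sup} if $\Omega\ne\R^3$).

Choose $t_0$ so that this supremum $N_k$ is at least $k$, and choose $(x_k,y_k,t_k)$ realising at least $N_k/2$. Write $d_k=d(x_k)$, $h_k=h(x_k)$ and $E_k=N_kd_k^{-4}h_k^{-\sigma}$. Then
\begin{equation}\label{peak}
\Theta(x_k,y_k,t_k)\ge\frac{E_k}2,\qquad\Theta(x,y,t)\le16E_k\Big(\frac{h_k}{h(x)}\Big)^\sigma\quad\text{if }|x-x_k|\le\frac{d_k}2,\ t\le t_k .
\end{equation}
Since $E_k\to\infty$, (H2) implies $t_k\to T$. Along a subsequence one of two scenarios takes place.

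\smallskip\noindent\textsc{Scenario 1.} $|v(x_k,t_k)|+|v(y_k,t_k)|=o(E_k)$.

\smallskip\noindent\textsc{Scenario 2.} $|v(x_k',t_k)|\ge cE_k$, where $x'_k$ is $x_k$ or $y_k$.

\section{Scenario 1}

In this scenario the limit lives in the whole space. We first obtain it in a H\"older class.

\begin{pro}\label{first}
In Scenario 1, $v$ has a blow-up limit $u$ in $\R^3$, with locally uniform convergence, such that (\ref{hol}) holds and $\curl u\not\equiv0$. If $\nu=0$, it is of type {\rm(D)}. If $\nu=1$, it can be chosen to satisfy (\ref{M}).
\end{pro}

\noindent\textsc{Proof.} Put $L=|x_k-y_k|$ and $A=|v(x_k,t_k)-v(y_k,t_k)|$. Then $A=o(E_k)$, while $A(h_k/L)^\alpha\ge E_k/3$ for large $k$. Hence $L/h_k\to0$. By (\ref{peak}), in $B(x_k,h_k/5)\times[0,t_k]$ we have
$$|v(x,t)-v(y,t)|\le CA(|x-y|/L)^\alpha,\qquad|v|\le CA(h_k/L)^\alpha .$$
Take $\tau=\min(L^2,L/A)$ and a solution of $X'=v(X,t)$, $X(t_k)=x_k$. On bounded intervals of $s$ the curve moves by $O(L(h_k/L)^\alpha)=o(h_k)$. The rescaled force is $O(L^{2-\alpha})$. Lemma \ref{comp}(a) gives a limit $u$ that is not constant in space at $s=0$, and Lemma \ref{pot} shows that $\curl u\not\equiv0$.

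By Lemma \ref{liou}(a), the case $AL\to0$ is impossible. If $AL\to\infty$, then $\nu=0$, and (\ref{sub}) follows from $|u|\le K|y|^\alpha$. If $AL$ has a finite positive limit, we repeat the argument with $1/L$ in place of $A$ and get $\lambda=\nu=1$.

In the last case (\ref{eq0}) gives $[u(s)-u(s')]^0_{0,r}\le C|s-s'|r^{2\alpha-1}$ for $r\ge1$. By (\ref{tele}), $S_Ru(0,s)-S_Ru(0,0)$ converges locally uniformly as $R\to\infty$. Write its limit as $\xi'(s)$, with $\xi(0)=0$. Since $|\nabla S_Ru|\le CR^{\alpha-1}$, the field $u(y+\xi(s),s)-\xi'(s)$ satisfies (\ref{M}). It is the limit of the rescalings along the curves $X+L\xi$. $\Box$

\medskip
A rescaling of a rescaling is again of the form (\ref{resc}). So, by a diagonal argument, limits of rescalings of the viscous solution just found are blow-up limits of $v$. The following statement therefore finishes Scenario 1.

\begin{pro}\label{second}
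Let $u$ be a continuous ancient solution in $\R^3$ with $\lambda=\nu=1$ that satisfies (\ref{hol}) and (\ref{M}). Then either a Galilean transform of $u$ is a mild bounded ancient solution satisfying (\ref{typeI}), or some rescalings of $u$ with viscosities tending to zero converge in $L_{2,\rm loc}$ to a solution of type {\rm(D)} with non-zero vorticity.
\end{pro}

\noindent\textsc{Proof.} \emph{Step 1. The pressure.} Because $|\nabla S_Ru|\le CR^{\alpha-1}$, condition (\ref{M}) is preserved by translations, dilations and Galilean transformations. Let $w$ be any such transform of $u$, with viscosity $\nu$. Since $2\alpha<1$, we may define
\begin{equation}\label{p}
p(x,t)=-\frac{|w|^2}3-{\rm p.v.}\!\int\big(\nabla^2\Gamma(x-y)-\nabla^2\Gamma(y)1_{|y|>1}\big):(w\otimes w)(y,t)\,dy .
\end{equation}
The field $g=w(t)-w(t')+\int_{t'}^t(\dv(w\otimes w)-\nu\Delta w+\nabla p)$ is curl free and divergence free, hence harmonic. So $g=S_Rg$, and this tends to zero pointwise by (\ref{M}). Thus $p$ is a pressure for $w$.

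Both $w$ and $p$ are locally H\"older in $x$. By the heat equation, $\nabla w$ is locally bounded and the local energy equality holds. Since $|\nabla^3S_R\Gamma(y)|\le C(R+|y|)^{-4}$, the equation also gives
\begin{equation}\label{means}
|\partial_tS_Rw(x,t)|\le C\int\frac{|w(y,t)|^2+\nu^2R^{-2}}{(R+|x-y|)^4}\,dy .
\end{equation}
For $u$ itself and $R\ge1$, the function $m_R(t)=S_Ru(x_0,t)$ therefore satisfies
\begin{equation}\label{ric}
|m_R'|\le CR^{-1}(|m_R|^2+R^{2\alpha}).
\end{equation}

\emph{Step 2. A Reynolds number.} Fix $z_0=(x_0,t_0)$. Call a pair $(R,U)$ of positive numbers admissible if, for some $b\in\R^3$,
\begin{equation}\label{adm}
\int_{-R/U}^0\int_{B(R)}|u(x_0+x+bt,t_0+t)-b|^3\,dx\,dt\le U^2R^4 .
\end{equation}
This property persists when $U$ increases. Let $U(z_0,R)$ be the infimum of the admissible $U$. It is locally bounded in $R>0$. By (\ref{ric}) and (\ref{hol}), $|u|\le CR^\alpha$ in $B(x_0,R)\times[t_0-cR^{1-\alpha},t_0]$ for $R\ge1$, with constants depending on $z_0$. Hence $U(z_0,R)\le C(z_0)R^\alpha$ for $R\ge1$.

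Suppose that $b$ works for $(R,U)$ and $b'$ works for $(R',U')$, where $R\le R'\le2R$ and $U/2\le U'\le2U$. Then
\begin{equation}\label{bb}
|b-b'|\le CU .
\end{equation}
Indeed, if $|b-b'|\ge2U$, the two slanted cylinders share a set of measure at least $cR^4/|b-b'|$. Adding the two inequalities (\ref{adm}) gives $|b-b'|^2R^4\le CU^2R^4$.

Assume first that $RU(z_0,R)<\Lambda$ for all $z_0$ and $R$. Let $b(z_0,R)$ work for $(R,\Lambda/R)$. By (\ref{bb}), $|b(z_0,R)-b(z_0)|\le C\Lambda/R$ for some vector $b(z_0)$. This vector does not depend on $z_0$. Otherwise two of the cylinders of large radius $R$ would share a set of measure $cR^4$, whereas both integrals (\ref{adm}) are $O(R^2)$.

After a Galilean transformation, $b(z_0)=0$. The cylinder in (\ref{adm}) then contains $Q(z_0,cR)$ with $c=c(\Lambda)$, and (\ref{typeI}) follows. In particular $\int_{t-1}^t|m_1|^3\le C$ uniformly in $x_0$ and $t$. By (\ref{ric}), $m_1$ is uniformly bounded, and by (\ref{hol}) so is $u$. Lemma \ref{liou}(b) now gives the first alternative.

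\emph{Step 3. Zooming out.} In the remaining case $R_k'U(z_k,R_k')\to\infty$ for some $z_k$ and $R_k'$. Put $\gamma=1/5>\alpha$. Choose $R_k\ge R'_k$ at which $U(z_k,R)R^{-\gamma}$ is at least half of its supremum over $R\ge R_k'$, and at least its value at $R_k'$. With $U_k=U(z_k,R_k)$ we get $\nu_k=1/(R_kU_k)\to0$.

The pairs $(2^jR_k,3\cdot2^{j\gamma}U_k)$, $j\ge0$, are admissible at $z_k$, with vectors $b_j$. By (\ref{bb}), $|b_j-b_0|\le C2^{j\gamma}U_k$. Let $w_k$ be the rescaling of $u$ with $A=U_k$ and $L=R_k$ along the line through $z_k$ with velocity $b_0$. Using (\ref{adm}) with $2^j$ comparable to a large fixed multiple of $r$, we find
\begin{equation}\label{L3}
\int_{-r^{1-\gamma}}^0\int_{B(r)}|w_k|^3\le Cr^{4+2\gamma}\qquad(r\ge1).
\end{equation}
Since $(R_k,U_k/2)$ is not admissible,
\begin{equation}\label{nontriv}
\int_{-2}^0\int_{B(1)}|w_k(y+bs,s)-b|^3\,dy\,ds>\frac14\qquad\text{for every }b\in\R^3 .
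\end{equation}

Write $Q_R=B(R)\times]-R,0[$. By (\ref{L3}), the norm of $r^{-4}\int_{B(r)}|w_k|^2$ in $L_{3/2}(-R,0)$ is at most $C(R)r^{-1/15}$ for $r\ge1$. This is summable over dyadic $r$. Together with the Calder\'on--Zygmund inequality, it bounds the pressures (\ref{p}) in $L_{3/2}(Q_R)$, modulo functions of time. The local energy equality and (\ref{means}) then give
\begin{equation}\label{diss}
\nu_k\int_{Q_R}|\nabla w_k|^2\le C(R),\qquad\|\partial_sS_rw_k(0,\cdot)\|_{L_{3/2}(-R,0)}\le C(R)r^{-1/15}\quad(r\ge1).
\end{equation}
Likewise, for each $r>0$, the fields $S_rw_k$ are precompact in $C(\overline Q_R)$.

For a field $w$ with mean $(w)_{x,r}$ over $B(x,r)$, put
$$o_r[w](x,s)=\Big(\frac1{|B(r)|}\int_{B(x,r)}|w(\cdot,s)-(w)_{x,r}|^3\Big)^{1/3}.$$
Fubini's theorem and the Sobolev--Poincar\'e inequality give
\begin{equation}\label{o}
\|w-S_rw\|_{L_3(B(R))}\le C\|o_r\|_{L_3(B(R+r))},\qquad o_r(x,s)^2\le\frac Cr\int_{B(x,r)}|\nabla w|^2 .
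\end{equation}
Comparison of consecutive means gives
\begin{equation}\label{chain}
|S_\ell w(x)-(w)_{x,2^j\ell}|\le C\sum_{i=0}^jo_{2^i\ell}(x).
\end{equation}

\emph{Step 4. The compact case.} Suppose that $\sup_k\|o_r[w_k]\|_{L_3(Q_R)}\to0$ as $r\to0$, for every $R$. By (\ref{o}), a subsequence of $w_k$ converges in $L_{3,\rm loc}$ to a solution $w$ of the Euler equations. Estimate (\ref{L3}) implies (\ref{sub}). If $\curl w=0$, then $w$ is harmonic, and (\ref{sub}) forces $w=b(s)$. By (\ref{diss}), $b$ is constant. This contradicts (\ref{nontriv}).

\emph{Step 5. Choice of a new scale and point.} Otherwise there are $R_0$ and $r_k\to0$ such that $\|o_{r_k}[w_k]\|_{L_3(Q_{R_0})}\ge c$ along a subsequence. We drop the index $k$. For $r,\kappa\in]0,1]$ put
$$\mathcal Q(\kappa)=Q_{R_0+1-\kappa},\qquad e(r,\kappa)=\|o_r[w]\|_{L_3(\mathcal Q(\kappa))}\le C .$$
The supremum of $\kappa\,e(r,\kappa)r^{-\alpha}$ is finite by (\ref{hol}), and it tends to infinity with $k$. Choose $(\ell,\kappa)$ realising at least half of it, and put $e=e(\ell,\kappa)$. Then, for large $k$,
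\begin{equation}\label{peak2}
\ell^\alpha=o(\kappa),\qquad e\ge\ell^\alpha,\qquad e(r,\kappa/2)\le4e\,(r/\ell)^\alpha\quad(0<r\le1).
\end{equation}

The field $S_\ell w$ is divergence free, Lipschitz in $x$ and of sublinear growth, so it generates a volume preserving flow. Let $X(s;z)$ be its trajectory through $z=(x,t)$. For $g\ge0$ define
$$\mathcal Mg(z)=\sup_{\theta>0}\Big(\frac1\theta\int_{t-\theta}^tg(X(s;z),s)^{5/2}ds\Big)^{2/5},\qquad \mathcal A_rg(z)=\Big(\frac1{|B(r)|}\int_{B(x,r)}g(\cdot,t)^3\Big)^{1/3}.$$
In Lagrangian coordinates, the one-dimensional maximal theorem gives $\|\mathcal Mg\|_3\le C\|g\|_3$. Also $\|\mathcal A_rg\|_3=\|g\|_3$. Let $\tilde o_r=o_r[w]1_{\mathcal Q(\kappa/2)}$, let $J$ satisfy $1/2<2^J\ell\le1$, and put
$$F=\sum_{j=0}^J2^{-2\alpha j}\mathcal M\tilde o_{2^j\ell}+\sum_{i,j\ge0}2^{\alpha j/2-i}\mathcal M\mathcal A_{2^i\ell}\,\tilde o_{2^{-j}\ell}.$$
By (\ref{peak2}), $\|F\|_3\le Ce$.

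For small $c_0>0$, consider the three subsets of $\mathcal Q(\kappa)$ on which
$$o_\ell\le c_0F,\qquad o_\ell\le c_0e,\qquad o_\ell\le c_0\nu e^3\ell^{-2}.$$
The integral of $o_\ell^3$ over each of them is at most $Cc_0e^3$. For the third set this follows from $\int_{\mathcal Q(\kappa)}o_\ell^2\le C\ell^2/\nu$, which is a consequence of (\ref{o}) and (\ref{diss}). The integral over all of $\mathcal Q(\kappa)$ equals $e^3$. Hence, for a fixed small $c_0$, some point $z=(x,t)\in\mathcal Q(\kappa)$ lies in none of the three sets. For $a=o_\ell(z)$ we obtain
\begin{equation}\label{good}
F(z)\le Ca,\qquad a\ge c_0\ell^\alpha,\qquad\frac{a\ell}\nu\ge c_0\frac{e^3}\ell\ge c_0\ell^{3\alpha-1}\to\infty .
\end{equation}

\emph{Step 6. The limit.} Let $W_k$ be the rescaling of $w$ with base time $t$, $A=a$ and $L=\ell$ along $X=X(\cdot\,;z)$. Its viscosity tends to zero by (\ref{good}). Moreover $S_1W_k(0,s)=0$ and $o_1[W_k](0,0)=1$.

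Fix $R$. As long as the trajectory stays in $\mathcal Q(\kappa/2)$, (\ref{chain}) gives $|X'|\le C+C\sum_{j\le J}\tilde o_{2^j\ell}(X,s)$. Here we used that the means of $w$ over balls of radius between $1/2$ and $1$ are bounded in $Q_{R_0+1}$, up to a multiple of $o_{2^J\ell}$, by (\ref{L3}) and (\ref{means}). By (\ref{good}), the time $R\ell/a$ is at most $CR\ell^{1-\alpha}$, and during it the trajectory moves by at most
$$CR\frac\ell a\,(1+a\ell^{-2\alpha})\le CR\ell^{1-2\alpha}=o(\kappa).$$
So, for large $k$, the region that corresponds to $Q_{4R}$ lies in $\mathcal Q(\kappa/2)$, where $\tilde o_r=o_r$.

Put $g_k(s)=\sum_{j\le J}2^{-3\alpha j}o_{2^j}[W_k](0,s)$. The bound $F(z)\le Ca$, together with (\ref{chain}) and (\ref{o}), gives
\begin{gather}
\|g_k\|_{L_{5/2}(-R,0)}\le C(R),\qquad\Big(\frac1{r^3}\int_{B(r)}|W_k(\cdot,s)|^3\Big)^{1/3}\le Cr^{3\alpha}g_k(s)\quad(1\le r\le2^J),\label{W1}\\
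\|W_k-S_rW_k\|_{L_{5/2}(-R,0;L_3(B(R)))}\le C(R)r^{\alpha/2}\qquad(r=2^{-j}).\label{W2}
\end{gather}
Letting $\theta\to0$ in the definition of $\mathcal M$, we get the same bounds at the single time $s=0$.

Let $\Phi$ be a divergence free test field. By the equation, $|\frac d{ds}\int W_k\cdot\Phi|\le C(\Phi)(1+g_k^2)$, and the right-hand side is bounded in $L_{5/4}(-R,0)$. So the functions $\int W_k\cdot\Phi$ are equicontinuous. For $r<1<r'$ write
\begin{align*}
W_k(y)={}&(W_k-S_rW_k)(y)+\big(S_{r'}W_k(y)-S_{r'}W_k(0)\big)\\
&+\big\{(S_r-S_{r'})W_k(y)+(S_{r'}-S_1)W_k(0)\big\}.
\end{align*}
The first term is small in $L_{5/2}(Q_R)$ for small $r$, by (\ref{W2}). The second is bounded by $CR(r')^{3\alpha-1}g_k$ when $r'\ge R$, so it is small for large $r'$. The term in braces and its spatial derivatives are integrals of $W_k$ against divergence free test fields, so it is precompact in $C(\overline Q_R)$. Thus a subsequence of $W_k$ converges in $L_{5/2,\rm loc}$ to a solution $W$ of the Euler equations. Since $6\alpha\le1$, (\ref{W1}) implies (\ref{sub}).

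Finally, the bounds at $s=0$ show that $W_k(\cdot,0)\to W^0$ in $L_{3,\rm loc}$ along a subsequence. The field $W^0$ is divergence free, has sublinear growth, and satisfies $o_1[W^0](0)=1$. By Lemma \ref{pot}, $\int W^0\cdot\Phi\ne0$ for some $\Phi=\curl\psi$ with $\psi\in C_0^\infty$. By equicontinuity, $\int W(\cdot,s)\cdot\Phi\neq0$ for almost all $s$ near zero. Hence $\curl W\not\equiv0$. $\Box$

\section{Scenario 2}

\begin{pro}\label{wall}
In Scenario 2, $v$ has a non-zero blow-up limit of type {\rm(A)} or {\rm(C)}, with locally uniform convergence.
\end{pro}

\noindent\textsc{Proof.} For small $\theta>0$, (\ref{peak}) and (\ref{press}) give
$$cE_k\le|v(x_k',t_k)|\le|S_{\theta h_k}v(x'_k,t_k)|+CE_k\theta^\alpha\le C(\theta h_k)^{-3}+CE_k\theta^\alpha .$$
Fixing $\theta$ small, we obtain $E_k\le Ch_k^{-3}$, and so $N_k\le C(d_k/h_k)^3$. Therefore $h_k/d_k\to0$, and $h=\rho$ in $\Omega\cap B(x_k,d_k/4)$ for large $k$. Let $X_k$ be a boundary point nearest to $x_k$.

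Suppose that $E_kh_k\to\infty$. Rescale with $A=E_k$ and $L=h_k$. The viscosity and the force tend to zero. By (\ref{peak}), Lemma \ref{comp}(d) applies and gives a limit of type (C). The images of the points $x_k'$ stay in a compact subset of $\R^3_+$, so the limit is not zero.

Suppose now that $E_kh_k\le C$. Define $\eta_k$ by
$$\eta_k^{\sigma-1}=16N_kd_k^{-4}=16E_kh_k^\sigma .$$
Then $\eta_k=o(d_k^4)$ and $h_k\le C\eta_k$. By (\ref{peak}),
\begin{equation}\label{dec}
|v|\le\eta_k^{\sigma-1}\rho^{-\sigma}\qquad\text{in }B(x_k,d_k/4)\times[0,t_k].
\end{equation}
Lemma \ref{sup} gives $|v|\le C/\eta_k$ in $B(x_k,d_k/8)\times[0,t_k]$. Proposition \ref{blim} with $M_k=1/\eta_k$ yields a mild bounded ancient solution in $\R^3_+$, with uniform convergence up to the wall on bounded sets. By (\ref{dec}), it satisfies $|u|\le x_3^{-\sigma}$. It is not zero, because $|x_k'-X_k|\le C\eta_k$ and
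$$\eta_k|v(x_k',t_k)|\ge c\,\eta_kE_k=\frac c{16}(\eta_k/h_k)^\sigma\ge c'>0 .\qquad\Box$$

\noindent\textsc{Proof of Theorem \ref{main}.} In Scenario 1 we apply Propositions \ref{first} and \ref{second}. In Scenario 2 we apply Proposition \ref{wall}. There the limit is non-zero and decays as $x_3\to\infty$, so its vorticity is non-zero by Lemma \ref{pot}. $\Box$

\section{Appendix I}

\noindent\textsc{Proof of Lemma \ref{divcurl}.} The number $N=\sup_x(d/R)^3h^{1/6}[w]_{x,h/4}$ is finite. If the lemma is false, there is a sequence of examples with Lipschitz constants tending to zero and $N_k/a_k\to\infty$. Choose $x_k$ realising at least $N_k/2$. The second hypothesis gives $N_k\le2a_k(d/h)^3$ at $x_k$, so $d(x_k)/h(x_k)\to\infty$.

Translate and dilate so that $x_k=e_3$ and $h(x_k)=1$. The domains then converge to $\R^3_+$. Normalise $w_k$ by $[w_k]_{e_3,1/4}=1$. On every bounded set, for large $k$,
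\begin{equation}\label{wh}
[w_k]_{x,h/4}\le3h^{-1/6},\qquad[w_k]^0_{x,h/2}\le o(1)h^{-1/6}.
\end{equation}

Let $\psi\in C_0^\infty(\R^3)$, and decompose it by a Whitney partition of unity subordinate to balls $B(x,h(x)/4)$. At most $Ch^{-2}$ balls of dyadic size $h$ meet its support, and each contributes at most $Ch^{3-1/6}$ to $\int w_k\cdot\psi$. So a subsequence of $w_k$ converges in $\mathcal D'(\R^3)$ to a divergence free distribution $w$ supported in $\{x_3\ge0\}$.

Let $\zeta$ be smooth, equal to $1$ on $]-\infty,1]$ and to $0$ on $[2,\infty[$. The same count gives
\begin{equation}\label{layer}
\limsup_k\Big|\int w_k\cdot\psi\,\zeta(x_3/\delta)\Big|\le C(\psi)\delta^{5/6}.
\end{equation}
By (\ref{wh}), $w$ is curl free in $\R^3_+$. Hence it is harmonic there, and $|w|\le Cx_3^{-1/6}$. By (\ref{layer}), it has no part concentrated on the wall. Lemma \ref{pot} and the decay show that $w=0$.

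Now let $\psi$ be any test field in the definition of $[w_k]_{e_3,1/4}$. The fields $S_{1/8}\psi$ form a precompact family in $C_0^\infty(\R^3_+)$, so $\int w_k\cdot S_{1/8}\psi\to0$ uniformly in $\psi$. Since $\nabla\Gamma_{1/8}\in L_1$, identity (\ref{newton}) gives
$$\Big|\int w_k\cdot(\psi-S_{1/8}\psi)\Big|\le C[w_k]^0_{e_3,1/2}\to0 .$$
This contradicts the normalisation. $\Box$

\section{Appendix II}

\noindent\textsc{Proof of Lemma \ref{liou}.} In the half space, the weak form of the equation extends to divergence free test fields $\phi$ that are smooth up to the wall and vanish on it. To see this, extend $\phi$ by zero, shift it upwards and mollify it. The Laplacian of the extension is a finite measure, and its singular part lies on the wall, where the continuous function $u$ vanishes.

For this weak formulation we use the theorem of Jia, Seregin and \v Sver\'ak \cite{JSS}: \emph{a bounded ancient solution of the Stokes system depends only on $t$ if $G=\R^3$, and has the form $(w_1(x_3,t),w_2(x_3,t),0)$ if $G=\R^3_+$.}

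We first show that a Stokes solution $w$ of the latter form vanishes if $|w|\le C(1+x_3)^\alpha$ and (\ref{M}) holds. Let $g(x_3,t)$ be a test function with $g(0,t)=0$ and $m(t):=\int_0^\infty g\,dx_3=0$. Testing with $(\eta(x')g,\,0,\,-\partial_1\eta\int_0^{x_3}g)$ gives
$$\iint w_1(\partial_tg+\partial_3^2g)=0 .$$
If $m\not\equiv0$, apply this to $g-m(t)g_R$, where $g_R(x_3)=\int\chi_R(x-c_R)\,dx'$. The additional terms are
$$\int m'(t)\,S_Rw_1(c_R,t)\,dt+O(R^{\alpha-2}),$$
and they tend to zero by (\ref{M}). So the odd extension of $w_1$ is an ancient caloric function of sublinear growth, uniformly in time. Hence $w_1=0$, and in the same way $w_2=0$.

(a) Let $\xi$ be any vector if $G=\R^3$, and a horizontal vector if $G=\R^3_+$. Then $u(\cdot+\xi,t)-u(\cdot,t)$ is a bounded Stokes solution. By \cite{JSS}, it is invariant under translation by $\xi$. Since $u$ grows sublinearly, it is zero. This settles the case of $\R^3$. In $\R^3_+$ we obtain $u=u(x_3,t)$ and $u_3=0$, so the preceding paragraph applies.

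(b) Fix $t_0<0$ and let $U$ be the right-hand side of (\ref{mild}). Solonnikov's estimates give
$$\int_G|\mathcal G(x,y,t)|\,dy\le C,\qquad\int_G|\mathcal K(x,y,t)|\,dy\le Ct^{-1/2},$$
see \cite{Sol} and \cite[Section 5]{SS}. Approximate $u\otimes u$ and $u(\cdot,t_0)$, boundedly and almost everywhere, by smooth fields with compact support in $G$, keeping the initial data divergence free. For the data, shift upwards, mollify, cut off at a large radius, and correct the divergence by Bogovskii's operator; the correction is uniformly bounded by scaling.

The corresponding solutions $U_n$ of the linear Stokes problem have finite energy. By the kernel estimates they are uniformly bounded and converge pointwise to $U$. So $U$ is a bounded weak solution with the same data and the same force $-\dv(u\otimes u)$ as $u$.

For $w=U_n(t)-U_n(t')$ with $|t-t'|\le1$, the equation gives $[w]^0_{x,r}\le C\min(1,1/r)$ uniformly in $n$. Also $[w]_{x,r}\le Cr^{-3/2}\|w\|_2$. In $\R^3_+$ we apply Lemma \ref{divcurl} in arbitrarily large balls, and in $\R^3$ we sum (\ref{tele}). In both cases $|S_Rw(c_R)|\le CR^{-1/6}$ for $R\ge1$, uniformly in $n$. Thus $U$ satisfies (\ref{M}).

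Extended by zero to $t<t_0$, the difference $u-U$ is a bounded ancient Stokes solution satisfying (\ref{M}). By \cite{JSS} and the argument above, it vanishes. This proves (\ref{mild}). $\Box$

\begin{thebibliography}{99}
\bibitem{AG} K. Abe, Y. Giga, Analyticity of the Stokes semigroup in spaces of bounded functions, Acta Math. 211 (2013).
\bibitem{AB1} D. Albritton, T. Barker, On local Type I singularities of the Navier--Stokes equations and Liouville theorems, arXiv:1811.00502.
\bibitem{AB2} D. Albritton, T. Barker, Localised necessary conditions for singularity formation in the Navier--Stokes equations with curved boundary, arXiv:1811.00507.
\bibitem{BP} T. Barker, C. Prange, Scale-invariant estimates and vorticity alignment for Navier--Stokes in the half-space with no-slip boundary conditions, arXiv:1906.08225.
\bibitem{BS} T. Barker, G. Seregin, Ancient solutions to Navier--Stokes equations in half space, J. Math. Fluid Mech. 17 (2015); arXiv:1503.07428.
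\bibitem{CIV} P. Constantin, M. Ignatova, V. Vicol, Regularity for axisymmetric Navier--Stokes with an Euler length, arXiv:2609.20762.
\bibitem{GS} Y. Giga, H. Sohr, Abstract $L^p$ estimates for the Cauchy problem with applications to the Navier--Stokes equations in exterior domains, J. Funct. Anal. 102 (1991).
\bibitem{JSS} H. Jia, G. Seregin, V. \v Sver\'ak, Liouville theorems in unbounded domains for the time-dependent Stokes system, J. Math. Phys. 53 (2012); arXiv:1201.1664.
\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin, V. \v Sver\'ak, Liouville theorems for the Navier--Stokes equations and applications, Acta Math. 203 (2009).
\bibitem{LR} Z. Lei, X. Ren, A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing, arXiv:2611.41379.
\bibitem{S1} G. Seregin, On Type I blowups of suitable weak solutions to Navier--Stokes equations near boundary, arXiv:1901.08842.
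\bibitem{S2} G. Seregin, Remarks on Type II blowups of solutions to the Navier--Stokes equations, arXiv:2304.04045.
\bibitem{S3} G. Seregin, On potential Type II blowups for the Navier--Stokes equations, arXiv:2606.29468.
\bibitem{SS} G. Seregin, V. \v Sver\'ak, Rescalings at possible singularities of Navier--Stokes equations in half space, arXiv:1302.0141.
\bibitem{Sh} R. Shahmurov, Endpoint architectures for Navier--Stokes, arXiv:2605.09797.
\bibitem{Si} L. Simon, Schauder estimates by scaling, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem{Sol} V. A. Solonnikov, On nonstationary Stokes problem and Navier--Stokes problem in a half-space with initial data nondecreasing at infinity, J. Math. Sci. 114 (2003).
\bibitem{V} A. Vasseur, Higher derivatives estimate for the 3D Navier--Stokes equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).
\bibitem{Y} J. Yang, Construction of maximal functions associated with skewed cylinders generated by incompressible flows and applications, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 39 (2022).
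\end{thebibliography}

\end{document}
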